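\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[vmargin=1in, hmargin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate[0]{label=(\alph*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Int}{int}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Stein Surfaces in $\mathbb{C}^3$ and Contact Braids in $S^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

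\begin{document}

\begin{abstract}
A nonsingular, properly embedded complex surface in $\C^3$ is Stein and has vanishing first Chern class. We prove that there is no other restriction on its diffeomorphism type. Every Stein surface with $c_1=0$, of finite or infinite topology, is diffeomorphic to a nonsingular surface $z^3+az+b=0$ with $a,b$ entire functions on $\C^2$. The same method realizes every closed contact 3-manifold with $c_1=0$ as a three-sheeted contact braid in the standard 5-sphere.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected Stein surface. By a theorem of Eliashberg and Gromov \cite{EG}, $X$ has a proper holomorphic embedding in $\C^4$. A \textit{hypersurface} in $\C^3$ will mean a nonsingular, properly embedded complex surface. Every hypersurface is cut out transversely by an entire function, so its canonical bundle is trivial. Thus $c_1(X)$ obstructs embedding in $\C^3$, and examples of Forster \cite{Forster} show that this obstruction occurs. One dimension lower there is no topological obstruction: every open orientable surface is diffeomorphic to a properly embedded complex curve in $\C^2$. This was proved by \v{C}erne and Forstneri\v{c} \cite{CF} for finite topology and by Alarc\'on and L\'opez \cite{AL} in general. The corresponding problem for surfaces is the following.

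\begin{question}\label{question}
Which smooth 4-manifolds are diffeomorphic to hypersurfaces in $\C^3$? Among Stein surfaces, is $c_1$ the only obstruction?
\end{question}

Our main result answers this, with no finiteness assumption on the topology.

\begin{maintheorem}\label{thmA}
Let $X$ be a connected Stein surface with $c_1(X)=0$. There are entire functions $a,b$ on $\C^2$ such that $\{z^3+az+b=0\}\subset\C^3$ is a hypersurface diffeomorphic to $X$ as an oriented manifold.
\end{maintheorem}

A connected 4-manifold is therefore diffeomorphic to a hypersurface if and only if it admits a Stein structure with $c_1=0$. As in \cite{CF,AL}, the complex structure is allowed to change, and we make no claim that the given one embeds. Together with work of Gompf \cite{Gompf}, Theorem \ref{thmA} also determines the homeomorphism types.

\begin{corollary}\label{cor}
A connected 4-manifold is homeomorphic to a hypersurface in $\C^3$ if and only if it is homeomorphic to the interior of a spin handlebody, possibly infinite, with all handles of index at most $2$. Every countable group is the fundamental group of a hypersurface, and uncountably many exotic $\mathbb{R}^4$'s are diffeomorphic to hypersurfaces.
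\end{corollary}

There is a parallel problem for boundaries. Kasuya \cite{Kasuya} showed that a closed contact 3-manifold embedded in $(S^5,\xi_{\mathrm{std}})$ has $c_1=0$. Etnyre and Furukawa \cite{EF} asked whether this is the only obstruction, and approached the question through braids. Identify the complement of a Hopf circle in $S^5$ with $S^3\times\C$. A \textit{contact braid of degree $d$} is a contact submanifold of $S^3\times\C$ whose projection to $S^3$ is a $d$-fold covering branched along a transverse link. We show that their approach always succeeds, with the least possible uniform degree.

\begin{maintheorem}\label{thmB}
A closed connected contact 3-manifold $(M,\xi)$ is contactomorphic to a contact braid in $(S^5,\xi_{\mathrm{std}})$ if and only if $c_1(\xi)=0$. The braid can be taken to have degree $3$ and simple branching.
\end{maintheorem}

\begin{rmk}[Two sheets are too few]
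On a branched double cover of $\C^2$ or $S^3$, the deck involution acts by $-1$ on rational cohomology in degrees $1$ and $2$. Products of classes of degree $1$ therefore vanish. This rules out $\C^*\times\C^*$ and $T^3$.
\end{rmk}

\textbf{Context and Related Work.} Our starting point is Lehman's construction of flexible surfaces \cite{Lehman} (see also \cite{LL}). He stabilizes a surface until its group of extendable mapping classes contains the image of a \textit{framed mapping class group}, in the sense of Calderon and Salter \cite{CS}. The framed change-of-coordinates principle then carries a construction made for one curve to every curve with the same winding number. We follow this scheme with holomorphic deformations in place of smooth isotopies. The framed mapping class group is supplied by the theorem of Portilla Cuadrado and Salter on plane curve singularities \cite{PS}.

Flexible pages and fibers were used for codimension two embeddings by Etnyre and Lekili \cite{EL}, Ghanwat and Pancholi \cite{GP}, and Pancholi and Presas \cite{PPr}. These embeddings are contact, smooth and symplectic respectively, and their targets have nontrivial topology. Loi and Piergallini \cite{LP} present compact Stein surfaces as branched covers of the bidisk, without embedding the covers. We know of no earlier construction of hypersurfaces in $\C^3$ with arbitrarily prescribed diffeomorphism type.

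Hilden, Lozano and Montesinos \cite{HLM} proved the smooth analogue of Theorem \ref{thmB}, and contact braids were constructed in many special cases in \cite{EF}. If one does not ask for a braid, Pancholi and Pandit \cite{PP} proved that $c_1(\xi)=0$ suffices when $H^2(M;\Z)$ has no 2-torsion. The $h$-principles of \cite{HH,CPP} reduce the general unbraided problem to homotopy theory. What is new in Theorem \ref{thmB} is the braiding and the bound on the degree. \newline

\textbf{General overview.} We build $a(t,x)$ and $b(t,x)$ as limits of polynomials, adding one Stein handle at a time. Suppose that over a bidisk $\{|t|\le r,\ |x|\le R\}$ the surface $z^3+az+b=0$ is a copy of a compact piece $W\subset X$, and that $t$ fibers it with fiber $F$. After enlarging $F$, the next handle is attached along a curve in a fiber. The hypothesis $c_1(X)=0$ says that this curve has winding number zero, and we know nothing else about it.

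Our stabilization is to add $(x/R_1)^m$ to $b$, where $R_1>R$. For large $m$ this is invisible over the bidisk, but it completes $F$ to the Milnor fiber of $z^3+x^m$. There the framed change-of-coordinates principle makes \textit{every} nonseparating curve of winding number zero a vanishing cycle. We use such vanishing cycles both to attach the desired handle and to cancel the topology created by the stabilization. They are inserted by polynomial approximation, as in Rudolph's construction of complex curves bounded by quasipositive links \cite{Rudolph}.

This enlarges the bidisk only in the $x$-direction. A shear then exchanges the roles of $t$ and $x$ without changing the topology, so that the bidisks exhaust $\C^2$. Alternating shears go back to Stehl\'e's embedding of the disk \cite{Stehle}. \newline

\textbf{Outline of the paper.} Section 2 expresses Weinstein handles in terms of framed open books. Section 3 matches any framed page with a trigonal curve and identifies the vanishing cycles of that curve. Theorem \ref{thmA} is proved in Section 4 and Theorem \ref{thmB} in Section 5. \newline

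\textbf{Conventions and notation.} Manifolds are oriented, diffeomorphisms preserve orientation, and contact structures are positive and cooriented. A \textit{framing} of a compact surface is a nowhere vanishing vector field $\phi$, taken up to homotopy unless stated otherwise. We write $\phi(c)$ for the winding number of a simple closed curve $c$. The closed disk of radius $r$ about $0\in\C$ is $D_r$, and $\beta=|z|^2\,d\arg z$.

\section{Open Books and Weinstein Handles}

We collect the contact topology that we need, keeping track of a trivialization of the contact planes. \newline

\textbf{Page framings.} Let $(Y,\xi)$ be a closed connected contact 3-manifold and $\theta:Y\setminus B\to S^1$ an open book. A contact form $\alpha$ is \textit{adapted} to $\theta$ if $\alpha>0$ on $B$ and $d\theta\wedge d\alpha>0$ off $B$. The open book \textit{supports} $\xi$ if $\xi$ is the kernel of an adapted form.

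\begin{theorem}[Giroux \cite{Giroux}; see \cite{Etnyre,BHH,LV} for proofs]\label{giroux}
Every Legendrian knot in $(Y,\xi)$ is a homologically nontrivial curve on a page of some supporting open book. Two contact structures supported by one open book are joined by a path of contact structures supported by it. Two open books supporting $\xi$ have positive stabilizations that are isotopic through open books supporting $\xi$.
\end{theorem}

Let $\tau$ be a trivialization of $\xi$ and $F$ a page of a supporting open book. The vectors positively transverse to both $\xi$ and $\Int F$ form a convex set containing the Reeb vector. Projection along them identifies $\xi$ with $TF$, so $\tau$ induces a framing of $F$, the \textit{page framing}. It is defined on all pages at once and is therefore preserved by the monodromy. Since $H^1(Y;\Z)\to H^1(F;\Z)$ is injective, the page framing determines $\tau$ up to homotopy.

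\subsection{Lefschetz cobordisms}
Start with $Y\times[0,1]$ and an open book on $Y$ with page $F$. Attach 1-handles of the form $(\text{band})\times D^2$ along the binding, enlarging $F$ to a surface $S$. Then attach 2-handles along curves $c_1,\dots,c_l\subset S$ on successive pages, each framed by $-1$ relative to its page. We call these \textit{Lefschetz handles}, and the result the \textit{Lefschetz cobordism} $(S;c_1,\dots,c_l)$. Its upper boundary has an open book with page $S$. A composition of Lefschetz cobordisms is again one.

We use three standard facts about a supporting open book \cite{LP,AO,Etnyre}.
\begin{enumerate}[label=(H\arabic*)]
\item A Weinstein 1-handle is the Lefschetz cobordism with one band and no curves.
\item A Weinstein 2-handle along a Legendrian knot on a page is the Lefschetz cobordism with no bands and that one curve.
\item A positive stabilization consists of one band and one curve crossing it once. It is a cancelling pair of Weinstein handles of types (H1) and (H2).
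\end{enumerate}
In each case the upper open book supports the upper contact structure.

If a Weinstein cobordism has a nowhere vanishing section $\Omega$ of its canonical bundle, then contracting $\Omega$ with the Liouville field trivializes the contact structure at each end.

\begin{proposition}\label{handles}
Let $(Z,\Omega)$ be such a cobordism from $Y$ to $Y'$ with at most one handle, of index $1$ or $2$. Fix a supporting open book on $Y$, with page $F$ and page framing $\phi$. Then $Z$ is diffeomorphic rel $Y$ to a Lefschetz cobordism $(S;c_1,\dots,c_l)$ such that
\begin{enumerate}
\item the upper open book supports the contact structure of $Y'$;
\item its page framing $\phi'$ restricts to $\phi$ on $F$;
\item each $c_i$ is nonzero in $H_1(S;\Z)$ and has $\phi'(c_i)=0$.
\end{enumerate}
These properties persist under positive stabilization. In particular $\partial S$ may be assumed connected.
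\end{proposition}

\begin{proof}
Suppose the handle has index 2, with attaching knot $K$. By Theorem \ref{giroux}, $K$ lies on a page of some supporting open book. It remains on a page under positive stabilization, which can be performed near a different page. By the last assertion of that theorem, the given open book also has $K$ on a page after positive stabilizations and an isotopy through supporting open books. Such an isotopy preserves the page framing.

In all cases, then, $Z$ is Weinstein homotopic to a composition of cobordisms of types (H1) and (H2). By (H3) this remains true after further stabilizations. Carry $\Omega$ along the homotopy. Property (a) is immediate. Each handle is attached away from a slightly shrunken copy of a reference page, which gives (b).

In (H2), the section $\Omega$ does not vanish on the tangent planes of the Lagrangian core disk. The attaching knot thus has rotation number zero, and this is its winding number on the page. Each curve is homologically nontrivial when its handle is attached, and adding bands is injective on $H_1$. This proves (c).
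\end{proof}

\subsection{Lifting contact structures}
The next lemma is the familiar construction of contact branched covers, in essentially the embedded form given in \cite{EF}. We omit pullbacks from the notation.

\begin{lemma}\label{lift}
Let $\alpha$ be a contact form on $Y$, let $M\subset Y\times\C$ be a closed 3-manifold, and let $p:M\to Y$ be the projection. Suppose that $p$ preserves orientation at its regular points. At its critical points, suppose that $TM$ contains the $\C$-factor and $\alpha\wedge d\beta>0$ on $M$. Let $\chi:M\to[0,1]$ be smooth and equal to $1$ near the critical set.
\begin{enumerate}
\item For small $\eps>0$ the form $\alpha+\eps\chi\beta$ is contact on $M$. Different choices of $\chi$ and $\eps$ are joined by paths of such forms.
\item Suppose that $\alpha$ is adapted to an open book $\theta$ whose binding contains no critical value, and that $d\theta\wedge d\beta>0$ on $M$ at the critical points. If $\chi$ vanishes near the preimage of the binding, then $\alpha+\eps\chi\beta$ is adapted to the open book $\theta\circ p$ for small $\eps>0$.
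\end{enumerate}
\end{lemma}

\begin{proof}
At a critical point $dp$ has rank at most one, so $d\alpha$ vanishes on $M$ there. Put $\eta=\chi\beta$. Then
\[(\alpha+\eps\eta)\wedge d(\alpha+\eps\eta)=\alpha\wedge d\alpha+\eps(\alpha\wedge d\eta+\eta\wedge d\alpha)+O(\eps^2).\]
The first term is nonnegative and vanishes only on the critical set, where the coefficient of $\eps$ is positive. Compactness gives (a), uniformly along any segment of functions $\chi$. For (b), apply the same argument to $d\theta\wedge d\alpha+\eps\,d\theta\wedge d\eta$ on the support of $\chi$.
\end{proof}

\section{Framed mapping class groups and trigonal curves}

\subsection{Framed surfaces}
Let $(\Sigma,\phi)$ be a connected framed surface. A curve $c$ is \textit{admissible} if it is nonseparating and $\phi(c)=0$. Suppose $\partial\Sigma$ is connected. Then a mapping class preserves $\phi$ up to homotopy if and only if it does so rel boundary, because $H^1(\Sigma,\partial\Sigma)\cong H^1(\Sigma)$. These classes form the framed mapping class group $\Mod(\Sigma)[\phi]$. The rule $c\mapsto\phi(c)+1$ defines a quadratic form on $H_1(\Sigma;\Z/2\Z)$, whose Arf invariant is additive under boundary connected sum.

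\begin{theorem}[Theorem 2.9 in \cite{RW}, Proposition 2.15 in \cite{CS}]\label{orbits}
Let $\Sigma$ be a compact connected surface of genus $g$ with nonempty boundary.
\begin{enumerate}
\item If $g\ge2$, the framings with given boundary values, up to homotopy rel boundary, form at most two orbits under $\Mod(\Sigma)$.
\item If $g\ge5$ and $\partial\Sigma$ is connected, then $\Mod(\Sigma)[\phi]$ is transitive on admissible curves.
\end{enumerate}
\end{theorem}

A framing extends uniquely over a positive stabilization so that the new curve has winding number zero. We call this a \textit{framed stabilization}. By Proposition \ref{handles}, it is how page framings change under positive stabilization.

\begin{lemma}\label{match}
Let $S$ and $\Sigma$ be connected framed surfaces with connected boundary and $g(\Sigma)\ge g(S)+2$. Suppose that a connected framed surface $F$ lies in the interior of each, with connected complement. Then there are a sequence of framed stabilizations $S\subset S^+$ and a diffeomorphism $S^+\to\Sigma$ that matches the framings and is the identity on $F$.
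\end{lemma}

\begin{proof}
Let $T_j$ be a regular neighborhood of a chain of $2j$ curves, framed so that all of them have winding number zero. Boundary connected sum with $T_j$ is a sequence of $2j$ framed stabilizations. The Arf invariant of $T_1$ is 1. If $e_1,\dots,e_4$ is the chain in $T_2$, the quadratic form takes the values $1,1,0,1$ on the symplectic basis $e_1,e_2,e_1+e_3,e_4$. So $T_2$ also has Arf invariant 1.

Put $k=g(\Sigma)-g(S)$. Let $S_0$ be the sum of $S$ with $k$ copies of $T_1$. Let $S_1$ be the sum of $S$ with $T_2$ and $k-2$ copies of $T_1$. Their Arf invariants differ. The complements of $\Int F$ in $S_0$, $S_1$ and $\Sigma$ are connected, have the same genus, which is at least 2, and have the same number of boundary components. We may thus identify $S_0$ and $S_1$ with $\Sigma$ rel $F$.

After homotopies, the three framings agree on $F$. They can also be made to agree on $\partial\Sigma$, where their winding numbers are equal by the Poincar\'e--Hopf theorem. The framings of $S_0$ and $S_1$ lie in different orbits of $\Mod(\Sigma\setminus\Int F)$, since their Arf invariants differ. By Theorem \ref{orbits}(a), one of these orbits contains the framing of $\Sigma$.
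\end{proof}

\subsection{Trigonal curves}
Fix $\kappa\in\C^*$ and an integer $m\ge7$ prime to 3. Let $\Lambda$ be the affine space of polynomials
\[f=z^3+a(x)z+b(x),\qquad \deg a<2m/3,\qquad b=\kappa x^m+\text{lower order terms}.\]
Let $\Lambda^*\subset\Lambda$ consist of those $f$ for which the affine curve $C_f=\{f=0\}$ is nonsingular. The triple cover $x:C_f\to\C$ is branched over the roots of $\delta=4a^3+27b^2$, whose leading term is $27\kappa^2x^{2m}$.

For $f$ in a compact convex subset of $\Lambda$ and $R$ large, the ends $C_f\cap\{|x|\ge R\}$ are therefore unbranched and form a trivial bundle. Each end is connected, as $m$ is prime to 3. For $f\in\Lambda^*$ put $\Sigma_f=C_f\cap\{|x|\le R\}$. The trivialization of the ends gives a monodromy homomorphism $\pi_1(\Lambda^*,f)\to\Mod(\Sigma_f)$. Its image preserves the \textit{Hamiltonian framing} $\phi_f=f_z\partial_x-f_x\partial_z$.

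The rescaling
\begin{equation}\label{scale}
f(x,z)\longmapsto s^{3m}f(s^{-3}x,\,s^{-m}z),\qquad s>0,
\end{equation}
preserves $\Lambda^*$, and contracts $\Lambda$ to $f_0=z^3+\kappa x^m$ as $s\to0$. Hence $\Sigma_f$ is the Milnor fiber of $f_0$. It has genus $m-1$ and one boundary component.

\begin{theorem}[Theorem A in \cite{PS}]\label{pcs}
Consider an isolated plane curve singularity, not of type $A_n$ or $D_n$, whose Milnor fiber has genus at least $5$. Its geometric monodromy group is the stabilizer of the Hamiltonian framing rel boundary.
\end{theorem}

A \textit{nodal disk} is a disk $\{g-w: w\in D_\eps\}\subset\Lambda$ such that the only singularity of its curves is a single node of $C_g$. A path in $\Lambda^*$ from $f$ to the boundary of a nodal disk determines a vanishing cycle on $\Sigma_f$.

\begin{proposition}\label{vanish}
Let $f\in\Lambda^*$.
\begin{enumerate}
\item The image of $\pi_1(\Lambda^*,f)\to\Mod(\Sigma_f)$ is $\Mod(\Sigma_f)[\phi_f]$.
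\item Every admissible curve on $\Sigma_f$ is the vanishing cycle of a path to a nodal disk.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ell(x,z)$ be a small generic linear form. The geometric monodromy group of $f_0$ is generated by the monodromy of the family $f_0+\ell-w$, $w\in\C$ \cite[Chapter 3]{AGV}. This family lies in $\Lambda$, and $\Lambda^*$ is connected. The singularity $f_0$ has 3-jet $z^3$, so it is not of type $A_n$ or $D_n$. Thus (a) follows from Theorem \ref{pcs}.

The same family contains a nodal disk. Join $f$ to it by a path. The vanishing cycle $c_0$ belongs to a basis of $H_1(\Sigma_f)$, and its Dehn twist preserves $\phi_f$, so $c_0$ is admissible. By Theorem \ref{orbits}(b), any admissible curve is the image of $c_0$ under an element of $\Mod(\Sigma_f)[\phi_f]$. By (a), we obtain that curve by preceding the path with a suitable loop.
\end{proof}

\section{Stein Surfaces in $\mathbb{C}^3$}

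We first say what it means for a pair of polynomials to model a Weinstein domain. We then give three modifications of such a pair, which combine into the inductive step (Proposition \ref{step}).

For holomorphic functions $a(t,x)$ and $b(t,x)$, put
\[G=z^3+az+b,\qquad V=\{G=0\}\subset\C^3,\qquad \delta=4a^3+27b^2.\]
The projection $p:V\to\C^2$ is proper, and is a covering over $\{\delta\ne0\}$. Write $V_Q=p^{-1}(Q)$. Where $V$ is nonsingular, meaning $dG\neq0$, it carries the nowhere vanishing residue form $\Omega_V=dt\wedge dx/G_z$.

\subsection{Models}
A \textit{bidisk} is a set $P=\{|u_1|\le1,\ |u_2|\le1\}$, where $(u_1,u_2)$ is a polynomial automorphism of $\C^2$. Call $P$ \textit{regular} if $V$ is nonsingular over $P$ and, at each point over $\partial P$, some vector tangent to $V$ strictly increases every $|u_i|$ that equals 1 there. A \textit{rounding} of $P$ is a domain
\[Q=\{g\le1\}\subset\Int P,\qquad g=|u_1|^{2n}+|u_2|^{2n}+\tfrac1n\left(|u_1|^2+|u_2|^2\right),\]
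with $n$ large. These domains exhaust $\Int P$. The form $\alpha=-dg\circ J$ is a contact form on $\partial Q$.

\begin{lemma}\label{round}
If $Q$ is a rounding of a regular bidisk, then $V_Q$ is a compact smooth manifold. Its boundary has a contact structure given by Lemma \ref{lift}(a) and trivialized by $\Omega_V$. A path of regular bidisks induces an isotopy of the domains $V_Q$ that respects these contact structures and the homotopy classes of their trivializations. The isotopy can be taken stationary over any compact set interior to all the bidisks.
\end{lemma}

\begin{proof}
The form $dg$ is a positive combination of $d|u_1|^2$ and $d|u_2|^2$. Along $\partial Q$ one of the coefficients tends to infinity with $n$, while the coefficient of $d|u_i|^2$ tends to zero wherever $|u_i|$ stays away from 1. By regularity and compactness, 1 is a regular value of $g\circ p$ for large $n$.

At a critical point of $p$ on $\partial V_Q$, the $z$-line is tangent to $V$ and is annihilated by $dg$. It is therefore the complex tangent line of $\partial V_Q$, and $\alpha\wedge d\beta>0$ there. So Lemma \ref{lift}(a) applies. The contact planes are close to the complex tangent lines, which are trivialized by contracting $\Omega_V$ with an outward normal. All of this is uniform along a path of bidisks. The remaining assertions follow from isotopy extension and Gray stability.
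\end{proof}

\begin{defn}
The bidisk $P=D_r\times D_R$ is \textit{fibered by $t$} if $V$ is nonsingular over $P$, the function $\delta$ has no zeros on $D_r\times\partial D_R$, and $t|_V$ has no critical points over $\partial D_r\times D_R$. Exchanging the coordinates defines \textit{fibered by $x$}.
\end{defn}

Such a bidisk is regular. The map $t:V_P\to D_r$ is a surface bundle near $\partial D_r$, and the boundaries of its fibers form a bundle over all of $D_r$. As for a Lefschetz fibration, $V_Q$ is $V_P$ with its corners rounded, and $\arg t$ is an open book on $\partial V_Q$ whose page is the fiber $F$ over $t=r$. We impose no condition on the interior critical points of $t$.

\begin{lemma}\label{support}
If $P$ is fibered by $t$, this open book supports the contact structure of $\partial V_Q$. Its page framing is the Hamiltonian framing $G_z\partial_x-G_x\partial_z$ of $F$.
\end{lemma}

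\begin{proof}
We have $\alpha=A\,d\arg t+B\,d\arg x$, with $A$ and $B$ increasing functions of $|t|$ and $|x|$ respectively. So $\alpha$ is adapted to $\arg t$ on $\partial Q$. As $n\to\infty$, the critical points of $p$ on $\partial V_Q$ accumulate only over the face $\{|t|=r,\ |x|<R\}$. Over compact subsets of this face, $\partial V_Q$ converges in $C^1$ to $V\cap\{|t|=r\}$, and a positive multiple of $\alpha$ converges to $d\arg t$. Hence Lemma \ref{lift}(b) applies for large $n$.

Over the same sets the pages converge to the fibers of $t$, and the contact planes to their tangent planes. Take an outward normal $\nu$ with $dt(\nu)=t$. Contracting $\Omega_V$ with $\nu$ gives the form $t\,dx/G_z$ on a fiber, and this form is constant on the Hamiltonian field.
\end{proof}

\begin{defn}
Let $W$ be a connected Weinstein 4-manifold with boundary, with a trivialization of its canonical bundle. A \textit{model} of $W$ consists of polynomials $a,b$, a fibered bidisk $P$, a rounding $Q$, and a diffeomorphism $h:W\to V_Q$. We require $h|_{\partial W}$ to be a contactomorphism that matches the trivializations up to homotopy.
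\end{defn}

Suppose $(a',b')$ is sufficiently close to $(a,b)$ on a neighborhood of $Q$, and let $V'$ be its surface. The segment between the two pairs gives a diffeomorphism $V_Q\cong V'_Q$, canonical up to isotopy. We make this identification without comment.

\subsection{Three modifications}
Call a pair of polynomials $(a,b)$ \textit{complete over $D_r$} if, for some $m$ and $\kappa$, the map $\lambda(t)=G(t,\cdot,\cdot)$ takes values in $\Lambda$, sends $\partial D_r$ into $\Lambda^*$, and $V$ is nonsingular over $D_r\times\C$. Then $D_r\times D_{R'}$ is fibered by $t$ for all large $R'$. We call the part of $V$ over such a bidisk the \textit{total space} of the pair. \newline

\textbf{Stabilizing the fiber.}

\begin{lemma}\label{complete}
Let $P=D_r\times D_R$ be fibered by $t$, with fiber $F$. Take $R_1>R$ close to $R$, and then $m$ large and prime to $3$. The pair $(a,\,b+(x/R_1)^m)$ is complete over $D_r$. Its fiber $\Sigma$ contains $F$ as a framed subsurface with connected complement, and its total space is $V_P\cup\big((\Sigma\setminus\Int F)\times D_r\big)$.
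\end{lemma}

\begin{proof}
Choose $R<R_1<R_2$ so that $\delta\ne0$ for $|t|\le r$ and $R\le|x|\le R_2$. Put $w=(x/R_1)^m$. For large $m$ the curves $\{G+w=0\}$, with $t$ fixed, belong to $\Lambda$, where $\kappa=R_1^{-m}$. Near $P$ the term $w$ tends to zero, so $P$ is still fibered and $V_P$ and the framing of $F$ are unchanged.

We claim that for $|t|\le r$ these curves have no singular point with $|x|\ge R$. At such a point
\[G_z=0,\qquad G=-w,\qquad xG_x=mG.\]
If $|x|\le R_2$, then $G$ is a critical value of a cubic with nonzero discriminant. By compactness $|G|$ is bounded below and $|xG_x|$ is bounded above, independently of $m$. This contradicts the third equation for large $m$. If $|x|\ge R_2$, the first equation gives $|G|\le C|x|^d$ with $C,d$ independent of $m$. This contradicts the second equation for large $m$.

It follows that the pair is complete, and that the parts of the fibers with $R\le|x|\le R'$ form a bundle over $D_r$, necessarily trivial. Each component of such a part maps onto the annulus $R\le|x|\le R'$. It therefore meets the connected boundary $\partial\Sigma$, so there is only one component.
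\end{proof}

\textbf{Inserting vanishing cycles.}

\begin{lemma}\label{insert}
Let $(a,b)$ be complete over $D_r$, and let $c_1,\dots,c_l$ be admissible curves in the fiber over $t=r$. There is a pair $(a',b')$, complete over $D_r$, whose total space and open book are obtained from those of $(a,b)$ by attaching Lefschetz handles along $c_1,\dots,c_l$. Over any given compact subset of $\Int D_r\times\C$, the pair $(a',b')$ can be taken arbitrarily close to $(a,b)$, and the inclusion of total spaces arbitrarily close to the identity.
\end{lemma}

\begin{proof}
Let $K\subset\C$ be the union of $D_r$, disjoint closed disks $\Delta_1,\dots,\Delta_l$ outside $D_r$, and arcs joining $r$ to the circles $\partial\Delta_i$. The arcs meet each other and the disks only at their endpoints, and they leave $r$ in the order in which the handles are to be attached. Extend $\lambda|_{D_r}$ continuously to $K$ as follows. Map $\Delta_i$ affinely onto a nodal disk, and map the $i$-th arc to a path in $\Lambda^*$ with vanishing cycle $c_i$. Proposition \ref{vanish}(b) provides these paths.

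The complement of $K$ is connected. By Mergelyan's theorem the extension is uniformly approximated on $K$ by a polynomial map $\widetilde\lambda:\C\to\Lambda$. For a close approximation, the total space over $D_r$ is unchanged. The curves over the rest of $K$ are nonsingular, apart from one Lefschetz singular fiber over each $\Delta_i$, with vanishing cycle $c_i$.

Let $U_j$ be Jordan domains with real analytic boundary that decrease to $K$. The family $\widetilde\lambda$ has finitely many singular fibers, so for large $j$ none lies over $\overline{U_j}\setminus K$. Its total space over $\overline{U_j}$ is then the required union of handles.

Let $\psi_j:D_r\to\overline{U_j}$ be the Riemann map with $\psi_j(0)=0$ and $\psi_j'(0)>0$. It extends holomorphically past $\partial D_r$. The component of $\Int K$ containing 0 is $\Int D_r$. By Carath\'eodory's kernel theorem, $\psi_j$ converges to the identity on compact subsets of $\Int D_r$. Fix a large $j$ and define $(a',b')$ by a Taylor polynomial of $\widetilde\lambda\circ\psi_j$ of high degree.
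\end{proof}

\textbf{Exchanging the coordinates.}

\begin{lemma}\label{turn}
Let $(a,b)$ be complete over $D_r$, let $R'$ be large, and let $N$ be a compact subset of the interior of $P'=D_r\times D_{R'}$. There are $r<s<r'$ such that the following holds for large $k$, with $u=x+(t/s)^k$. The bidisk $P''=\{|t|\le r',\ |u|\le R'\}$ is fibered by $u$ in the coordinates $(t,u)$. It is joined to $P'$ by a path of regular bidisks, each containing $N$ in its interior.
\end{lemma}

\begin{proof}
Choose $r<s<r'$ with $\lambda(t)\in\Lambda^*$ for $r\le|t|\le r'$. Choose $R_0\ge1$ such that $\delta\ne0$ for $|t|\le r'$ and $|x|\ge R_0$. We assume $R'\ge2R_0$. The path consists of the bidisks
\[\{|t|\le r,\ |x+\sigma(t/s)^k|\le R'\},\quad 0\le\sigma\le1,\qquad\text{followed by}\qquad\{|t|\le\rho,\ |u|\le R'\},\quad r\le\rho\le r'.\]
For large $k$ they all contain $N$ in their interiors.

We check regularity. The function $t$ is a submersion on $V$ for $r\le|t|\le r'$, and there is nothing to check where $p$ is a local biholomorphism. This leaves the critical points of $p$ at which the second inequality is an equality. At such a point $|x|<R_0$, so $|t/s|^k>R'-R_0\ge1$. Thus $|t|>s$, and the point belongs to the second family. There $G_z=0$, and $G_x\ne0$ because the fiber of $t$ is nonsingular. The vector
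\[v=t\,\partial_t-t\,(G_t/G_x)\,\partial_x\]
is tangent to $V$ and increases $|t|$. The critical points of $p$ with $r\le|t|\le r'$ form a compact set, so $|dx(v)|\le C$ with $C$ independent of $k$. Since $|x/u|\le1/2$,
\[\operatorname{Re}\frac{du(v)}{u}=\operatorname{Re}\left(\frac{dx(v)}{u}+k\Big(1-\frac xu\Big)\right)\ge\frac k2-\frac{C}{R'}>0\]
for large $k$. So $v$ also increases $|u|$. This proves regularity, and shows that $u|_V$ has no critical points over the face $|u|=R'$ of $P''$.

Finally, on the face $|t|=r'$ of $P''$ we have $|x|\ge(r'/s)^k-R'\ge R_0$ for large $k$, so $\delta\neq0$ there.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{step}
Let $W'$ be obtained from $W$ by attaching a Weinstein cobordism with at most one handle, of index $1$ or $2$. Fix a trivialization of the canonical bundle of $W'$. Let $(a,b,P,Q,h)$ be a model of $W$ with $P=D_r\times D_R$ fibered by $t$, and let $N\subset\Int P$ be a compact neighborhood of $Q$. Then $W'$ has a model $(a'',b'',P'',Q'',h'')$, fibered by $x$, such that
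\begin{enumerate}
\item $P''\supset D_r\times D_{R+1}$, and $Q''$ contains $N$ and $\frac12P''$ in its interior;
\item $(a'',b'')$ is as close as we wish to $(a,b)$ on $N$;
\item $h''|_W$ is isotopic to $h$ in the interior of $V''_{Q''}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{support}, the model gives a supporting open book on $\partial W$ whose page is the fiber $F$ with its Hamiltonian framing. The page is connected, since $\partial W$ is. Proposition \ref{handles} presents $W'\setminus\Int W$ as a Lefschetz cobordism with framed page $S\supset F$ and $\partial S$ connected. We regard $S$ as built from $F$ by adding a collar and then bands. Every component of $S\setminus F$ meets $\partial S$, so $S\setminus F$ is connected.

Apply Lemma \ref{complete} with $m-1\ge g(S)+2$. This gives a complete pair with fiber $\Sigma\supset F$. By Lemma \ref{match}, after further positive stabilizations of the Lefschetz cobordism, we may identify $S$ with $\Sigma$ as framed surfaces, rel $F$. The total space of the complete pair is then $W$ together with all the 1-handles of the cobordism. The curves $c_1,\dots,c_l$ of the cobordism have winding number zero and are homologically nontrivial. Since $\partial\Sigma$ is connected, they are admissible.

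Apply Lemma \ref{insert} to these curves, obtaining a complete pair $(a',b')$. Let $Q'$ be a rounding of $P'=D_r\times D_{R'}$, where $R'\ge R+1$ is large. The two handle decompositions agree, so we have a diffeomorphism $h':W'\to V'_{Q'}$ whose restriction to $W$ is isotopic to $h$. It matches the boundary open books and their page framings. Both open books are supporting, by Proposition \ref{handles} and Lemma \ref{support}. The two contact structures are thus joined by a path of supported ones, along which the page framing is constant. By Gray stability we may isotope $h'$ to be a contactomorphism on the boundary. It matches the trivializations, since these are determined by the page framings. So we have a model of $W'$ fibered by $t$.

Lemmas \ref{turn} and \ref{round} carry this model to the bidisk $P''$ by an isotopy that is stationary over $N$. Pass to the coordinates $(t,u)$ and rename $u$ as $x$. That is, put $a''(t,x)=a'(t,x-(t/s)^k)$, and define $b''$ in the same way. This change of coordinates preserves the residue form, and on $N$ it tends to the identity as $k\to\infty$. Each of the three modifications is therefore arbitrarily small on $N$. Taking the roundings close enough to their bidisks gives (a), (b) and (c).
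\end{proof}

Exchanging $t$ and $x$ only changes the sign of $\Omega_V$, so the proposition also holds with their roles reversed. Iterating it proves our main result.

\setcounter{maintheorem}{0}
\begin{maintheorem}
Let $X$ be a connected Stein surface with $c_1(X)=0$. There are entire functions $a,b$ on $\C^2$ such that $\{z^3+az+b=0\}\subset\C^3$ is a hypersurface diffeomorphic to $X$ as an oriented manifold.
\end{maintheorem}

\begin{proof}
Exhaust $X$ by components of regular sublevel sets of a strictly plurisubharmonic Morse exhaustion, beginning with a small ball about a minimum. In each cobordism between consecutive domains, cancel the 0-handles against 1-handles by a Weinstein homotopy, and subdivide \cite[Chapters 10 and 12]{CE}. We obtain an exhaustion $W_0\subset W_1\subset\cdots$ in which $W_0$ is the standard ball and each cobordism has at most one handle, of index 1 or 2. Since $c_1(X)=0$, we may fix a trivialization of the canonical bundle over all of $X$.

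The pair $(a_0,b_0)=(0,-x)$ over $D_1\times D_1$ gives a ball whose boundary open book has disk pages. This is a model of $W_0$. Proposition \ref{step} now yields models $(a_j,b_j,P_j,Q_j,h_j)$ of all the $W_j$, fibered alternately by $t$ and by $x$. Both radii of $P_j$ tend to infinity, so the $Q_j$ exhaust $\C^2$.

Let $N_j\subset \Int Q_{j+1}$ be the neighborhood of $Q_j$ used at the next step. There is $\eta_j>0$ such that the surfaces of all holomorphic pairs within $\eta_j$ of $(a_j,b_j)$ on $N_j$ are nonsingular over $Q_j$ and transverse to $\partial Q_j\times\C$. These pairs form a convex set, so their surfaces over $Q_j$ are canonically identified up to isotopy. Choose $(a_{j+1},b_{j+1})$ within $2^{-j-2}\min(1,\eta_0,\dots,\eta_j)$ of $(a_j,b_j)$ on $N_j$.

The pairs converge to a pair of entire functions $(a,b)$, which lies within $\eta_j$ of $(a_j,b_j)$ on $N_j$ for every $j$. Its surface $V$ is therefore a hypersurface. We obtain diffeomorphisms $h_j:W_j\to V_{Q_j}$ such that $h_{j+1}|_{W_j}$ is isotopic to $h_j$ in the interior of $V_{Q_{j+1}}$. By isotopy extension we may successively arrange that $h_{j+1}|_{W_j}=h_j$. The union of the $h_j$ is a diffeomorphism $X\to V$.
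\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A hypersurface is Stein, so it is the interior of a handlebody with handles of index at most 2. It is spin because $c_1=0$. Conversely, a spin handlebody of this kind is parallelizable, and so has an almost complex structure with $c_1=0$. Gompf \cite[Section 3]{Gompf} proves that every homotopy class of almost complex structures on its interior is induced by a homeomorphism from a Stein surface. Apply Theorem \ref{thmA} to that surface.

Every countable group is the fundamental group of a locally finite 2-complex. A handlebody thickening this complex is spin for suitable framings of its 2-handles. Finally, uncountably many exotic $\mathbb{R}^4$'s admit Stein structures \cite[Section 3]{Gompf}, and these have $c_1=0$.
\end{proof}

\section{Three sheets for contact 3-manifolds}

For Theorem \ref{thmB}, a smooth loop in $\Lambda^*$ takes the place of a holomorphic disk in $\Lambda$. Let $S^3=\{|t|^2+|x|^2=1\}$. The standard contact form $\alpha=|t|^2d\arg t+|x|^2d\arg x$ is adapted to the open book $\theta=\arg t$. The map
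\[S^3\times\C\to S^5,\qquad(t,x,z)\mapsto(t,x,z)/\sqrt{1+|z|^2},\]
is a diffeomorphism onto the complement of the circle $\{t=x=0\}$. It pulls $\xi_{\mathrm{std}}$ back to $\ker(\alpha+\beta)$.

\begin{maintheorem}
A closed connected contact 3-manifold $(M,\xi)$ is contactomorphic to a contact braid in $(S^5,\xi_{\mathrm{std}})$ if and only if $c_1(\xi)=0$. The braid can be taken to have degree $3$ and simple branching.
\end{maintheorem}

\begin{proof}
Necessity is Kasuya's observation \cite{Kasuya}: the normal bundle of $M$ in $S^5$ is trivial, so $c_1(\xi)$ is the restriction of $c_1(\xi_{\mathrm{std}})=0$.

Conversely, fix a trivialization of $\xi$ and a supporting open book with connected binding. Apply Lemma \ref{match} with $F$ a disk. After positive stabilizations, the framed page becomes $(\Sigma_f,\phi_f)$ for some large $m$ and some $f\in\Lambda^*$. The monodromy preserves the page framing. By Proposition \ref{vanish}(a), it is the monodromy of a smooth loop $\theta\mapsto f^\theta$ in $\Lambda^*$.

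The polynomials for which $\delta$ has a multiple root form a proper subvariety of $\Lambda$, so we may assume the loop avoids them. Then each $x:C_{f^\theta}\to\C$ is simply branched over $2m$ distinct points $x_i(\theta)$. By the rescaling \eqref{scale}, we may take the loop as close as we wish to $f_0=z^3+\kappa x^m$, and the $x_i(\theta)$ and their derivatives as small as we wish.

Let $\rho(x)$ be a cutoff function equal to 1 for $|x|\le1/2$ and to 0 for $|x|\ge3/4$. Define
\[M'=\left\{(t,x,z)\in S^3\times\C\ :\ f_0(x,z)+\rho(x)\big(f^{\arg t}(x,z)-f_0(x,z)\big)=0\right\}.\]
The equation is smooth near $t=0$, where $\rho$ vanishes. Over $|x|\ge1/2$ the cubic is close to $f_0$ and has three distinct roots. Over $|x|\le1/2$ we have the family of nonsingular curves $C_{f^\theta}$. So $M'$ is a smooth manifold, and $M'\to S^3$ is a simple triple cover branched along the closed braid traced by the $x_i(\theta)$. Near the binding the equation does not depend on $\theta$. The lifted open book therefore has page $\Sigma_f$ and the monodromy of the loop, rel boundary. It is the open book we began with.

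Orient $M'$ by $\theta$ followed by the orientation of the pages. At a ramification point the page is tangent to the $z$-line, so $d\theta\wedge d\beta>0$. Along the branch link, parametrized by $\theta$, the form $\alpha$ takes the value $|t|^2+\operatorname{Im}(\overline{x_i}\,x_i')>0$. So the link is transverse, and $\alpha\wedge d\beta>0$ at the ramification points. By Lemma \ref{lift}, for small $\eps$ the form $\alpha+\eps\beta$ is contact on $M'$, and its kernel is isotopic to a contact structure supported by the lifted open book. By Theorem \ref{giroux}, it is contactomorphic to $\xi$. The image of $M'$ under $z\mapsto\sqrt{\eps}\,z$ is the required braid.
\end{proof}

\begin{rmk}
The embedding sends pages to pages of the open book $\arg t$ on $S^5$, whose page is the 4-ball and whose monodromy is trivial. So $c_1(\xi)=0$ also characterizes the contact 3-manifolds that have a contact open book embedding in the trivial open book. The proof does not control the isotopy class of the embedding. In particular, it does not show that a given contact submanifold of $S^5$ is isotopic to a braid.
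\end{rmk}

\end{document}
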